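\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{prob}[lemma]{Problem}
\newtheorem{rem}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathcal F}
\newcommand{\Hh}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\Reg}{\mathcal R}
\newcommand{\ten}{\otimes}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\allowdisplaybreaks

\begin{document}

\title[The isomorphism problem for $q$-gaussian factors]
{The isomorphism problem for finitely generated $q$-gaussian factors\\
-- A variational approach --}
\author{Claude}
\date{Autonomous unpublished manuscript}

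\begin{abstract}
We show that for $0<|q|<1$ the factor generated by a large finite number $n$
of $q$-gaussian variables determines both $q$ and $n$. The proof rests on a
variational problem for a quotient of fourth moments. It has a critical point
close to the generators, which is canonical up to unitary conjugacy and
rotation, and the critical value is a strictly increasing function of $q$. This
complements the theorem of Ding and Yang for infinitely many generators.
\end{abstract}
\maketitle

{\bf Content:}
\begin{enumerate}
\item[0.] Introduction and notation
\item[1.] Preliminaries
\item[2.] Critical systems
\item[3.] A local uniqueness result
\item[4.] Bimodules on Fock space
\item[5.] Eigenvectors at the edge of the spectrum
\item[6.] Locating the generators
\item[7.] Applications to the isomorphism problem
\end{enumerate}

\setcounter{section}{-1}
\section{Introduction and Notation}

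The $q$-gaussian variables of Bo\.zejko and Speicher \cite{BS,BKS} connect
fermionic, free and classical gaussian variables. Their linear span does not
see the parameter. Junge \cite{Ju} proved a Khintchine type inequality in $L_1$
which has the same form and the same constants for all $-1\le q\le1$. Its
fermionic case places the operator Hilbert space in the predual of a
hyperfinite factor. It is an old question whether the von Neumann algebra
generated by these variables depends on $q$.

Let $\Gamma_q^n$ be the algebra with $n$ generators, $-1<q<1$. For $n\ge2$ it is
a factor \cite{Ri}, it is not injective \cite{No}, and $\Gamma_0^n$ is the free
group factor $L(\mathbb F_n)$. Guionnet and Shlyakhtenko \cite{GS} proved
$\Gamma_q^n\cong\Gamma_0^n$ when $|q|$ is below a bound depending on the finite
number $n$. Several features of the free case persist for all $q$. The creation
operators generate the Cuntz--Toeplitz algebra \cite{Ku}, there is a conjugate
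system \cite{MS}, and the Akemann--Ostrand property holds \cite{BCKW,KSW}. In
the free case even $n$ is lost, according to the recent preprint \cite{OA}.

More is known for infinitely many generators. Caspers \cite{Ca}, building on
\cite{BCKW}, showed that $\Gamma_q^\infty\not\cong\Gamma_0^\infty$ for $q\ne0$,
and Ding and Yang \cite{DY} proved that the factors $\Gamma_q^\infty$ are
pairwise non-isomorphic. We refer to \cite{DT,Is} for the $q$-Araki--Woods
factors. The obstruction in \cite{BCKW,Ca} is a failure of the Akemann--Ostrand
property, so it is absent when $n$ is finite. In this paper we classify the
factors with a large finite number of generators.

We fix $0<a<\frac12$ and put $I_a=\{q\in\R: a\le|q|\le1-a\}$. The letters $C$
and $c$ denote positive constants which depend only on $a$.

\begin{theorem}\label{main}
There is an integer $n_0(a)$ with the following property. Let $q\in I_a$ and
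$n_0(a)\le n<\infty$. Let $|p|\le1-a$ and $1\le m<\infty$. Then
\[ \Gamma_q^n\cong\Gamma_p^m\quad\text{if and only if}\quad
   p=q\ \text{ and }\ m=n .\]
\end{theorem}

In particular, for each large $n$ there is a continuum of pairwise
non-isomorphic factors $\Gamma_q^n$. By \cite{GS} the bound $n_0(a)$ must tend to
infinity as $a\to0$.

The generators $x_1,\dots,x_n$ recover $q$, up to an error which vanishes as
$n\to\infty$, through the quotient
\begin{equation}\label{quot}
 \mathcal Q(y)=\frac{\sum_{i,j}\tau(y_iy_jy_iy_j)}{\sum_{i,j}\tau(y_iy_jy_jy_i)} .
\end{equation}
This number changes when the generators are perturbed, so it is not an
invariant. We obtain an exact invariant by moving from $x$ to a nearby critical
point of $\mathcal Q$. For a tuple $y$ and $h\in\C^n$ we write
$y(h)=\sum_jh_jy_j$.

\begin{theorem}\label{second}
Let $q\in I_a$ and $n\ge n_0(a)$. There are selfadjoint elements
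$y_1,\dots,y_n\in\Gamma_q^n$ and a real number $\la_n(q)$ such that:
\begin{enumerate}
\item[i)] $\|y_j-x_j\|_\infty\le Cn^{-1/2}$, and for all $j$
\[ \sum_i y_iy_jy_i=\frac{\la_n(q)}2\sum_i(y_i^2y_j+y_jy_i^2) .\]
\item[ii)] The function $\la_n$ is strictly increasing on $I_a$.
\item[iii)] For every automorphism $\theta$ of $\Gamma_q^n$ there are a unique
$O\in O(n)$ and a unitary $u$, unique up to a scalar, with
$\theta(y(h))=u\,y(Oh)\,u^*$ for all $h$. This defines a split surjection
$\operatorname{Out}(\Gamma_q^n)\to O(n)$.
\end{enumerate}
\end{theorem}

The critical point is constructed in section 2. We let $q$ be complex there, so
that ii) follows from Cauchy's estimate. In section 3 we show that two such
critical points which are close in $L_2$ are conjugate. The main difficulty is
global: an isomorphism may send the generators to elements of arbitrarily high
degree, and we have to bring them back with one unitary. For this we study the
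operator $\Phi\eta=\frac1n\sum_ix_i\eta x_i$ on bimodules. Section 4 describes
the bimodules attached to the second set of generators, and section 5 shows that
the extreme eigenvectors of $\Phi$ are almost tracial. In section 6 a deformation
argument produces such an eigenvector, and the unitary is read off from its
tensor powers. The theorems are deduced in section 7.

Several ideas come from earlier work. The operator $\Phi$ appears in
\cite{BKS,BCKW}, and the row and column estimates are of the kind used in
\cite{No,Ju}. The deformation argument follows the scheme of Popa \cite{Po},
with the rotations of Avsec \cite{Av}. The bimodules of section 4 go back to
\cite{Shl,Av}. Their lowest weight decomposition has a counterpart in \cite{LS},
and the analytic family in Lemma \ref{pert} is modelled on \cite{PS}. The gauge
fixing in section 2 is DeTurck's device \cite{De}. The equation in i) is a
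relative of the Yang--Mills relations of \cite{CD}.

\section{Preliminaries}

Scalar products are linear in the second variable, and $\tr$ is the normalized
trace of a matrix. Let $H=\C^n$ with basis $(e_i)$. The $q$-Fock space
$\F=\bigoplus_d\F_d$ is the sum of the spaces $H^{\ten d}$ with scalar products
$\ip{v}{P_dw}_0$. Here $P_d=\sum_\pi q^{\operatorname{inv}(\pi)}U_\pi$, the
operators $U_\pi$ permute the factors, and $\ip{\cdot}{\cdot}_0$ is the usual
scalar product. The number operator $N$ and the left and right creation
operators satisfy
\begin{equation}\label{rel}
\begin{gathered}
 \ell_i^*\ell_j=\delta_{ij}+q\ell_j\ell_i^*,\qquad
 r_i^*r_j=\delta_{ij}+qr_jr_i^*,\\
 [\ell_i,r_j]=0,\qquad [\ell_i^*,r_j]=\delta_{ij}q^N .
\end{gathered}
\end{equation}
The algebra $\Gamma_q^n$ is generated by $x_i=\ell_i+\ell_i^*$. The vacuum
defines a faithful trace $\tau$, we have $L_2(\Gamma_q^n)=\F$, and right
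multiplication by $x_i$ is $r_i+r_i^*$. We write $W(v)$ for the element which
corresponds to a finite tensor $v$. For $-1\le r\le1$ the map $r^N$ is unital,
completely positive and trace preserving, and $O(n)$ acts by automorphisms
\cite{BKS}. A \emph{$q$-gaussian $n$-system} in a tracial von Neumann algebra is
the image of $(x_i)$ under a trace preserving embedding.

Let $|q|\le1-a$. We use two dimension free inequalities of Bo\.zejko \cite{Bo},
see also \cite{No}. The concatenation of tensors satisfies
\begin{equation}\label{conc}
 \|\F_d\ten\F_e\to\F_{d+e}\|\le C ,
\end{equation}
and
\begin{equation}\label{haag}
 \|W(v)\|_\infty\le C(d+1)\|v\|\qquad(v\in\F_d).
\end{equation}
By duality \eqref{haag} gives
\begin{equation}\label{ultra}
 \|r^Ng-\tau(g)\|_2\le C|r|\,\|g\|_1\qquad(|r|\le1-a).
\end{equation}
We also need a form of Haagerup's Cauchy--Schwarz inequality \cite{Ha}. If $b,b'$
are bounded and selfadjoint and $v\in L_2$, then
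\begin{equation}\label{cs}
 |\tau(v^*bvb')|^2\le\tau(b|v^*|b|v^*|)\;\tau(b'|v|b'|v|) .
\end{equation}
It follows by writing $v=|v^*|^{1/2}w|v|^{1/2}$ with a partial isometry $w$.

An $n$-tuple $\eta=(\eta_j)$ of vectors always carries the averaged norm
$\|\eta\|=(\frac1n\sum_j\|\eta_j\|^2)^{1/2}$. Tuples in a tracial algebra are
regarded as tuples in $L_2$. Error terms in an identity with a free index $j$
refer to this norm. For $O\in O(n)$ we put $(Ox)_j=x(Oe_j)$. On a bimodule we
define
\[ \Phi_{x',x}\,\eta=\frac1n\sum_ix_i'\,\eta\,x_i,\qquad \Phi_x=\Phi_{x,x}. \]
For selfadjoint tuples this operator is selfadjoint.

\begin{lemma}\label{basic}
Let $|q|\le1-a$ and let $x$ be a $q$-gaussian $n$-system.
\begin{enumerate}
\item[i)] $\|\frac1n\sum_ix_i^2-1\|_\infty\le Cn^{-1/2}$.
\item[ii)] If $x$ consists of the first $n$ generators of $\Gamma_q^m$ and
$O\in O(n)$, then $\|\Phi_{Ox,x}-\tr(O)q^N\|\le Cn^{-1/2}$ on $L_2(\Gamma_q^m)$.
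\item[iii)] For a tuple $\eta$ in a left, respectively right, module,
\begin{align*}
 \tfrac1n\textstyle\sum_ix_ix_j\eta_i
 &=q\,x_j\big(\tfrac1n\textstyle\sum_ix_i\eta_i\big)+O(n^{-1/2}\|\eta\|),\\
 \tfrac1n\textstyle\sum_i\eta_ix_jx_i
 &=q\,\big(\tfrac1n\textstyle\sum_i\eta_ix_i\big)x_j+O(n^{-1/2}\|\eta\|).
\end{align*}
\item[iv)] $\|\frac1n\sum_ix_i\ten b_i\|\le Cn^{-1/2}\max_i\|b_i\|$ for arbitrary
operators $b_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{conc} the row $(\ell_i)$ and the column $(\ell_i^*)$ have norm at most
$C$. Hence $\sum_i\ell_iB_i$ and $\sum_iB_i\ell_i^*$ have norm at most
$C\sqrt n\max\|B_i\|$, and the same holds for the $r_i$. This proves iv). It
also proves i) and ii), once \eqref{rel} is used to move annihilators to the
right. For iii) we compute
\[ x_ix_j-qx_jx_i=\ell_i\ell_j-q\ell_j\ell_i+\ell_i^*\ell_j^*-q\ell_j^*\ell_i^*
   +(1-q^2)\ell_i\ell_j^*+(1-q)\delta_{ij}. \]
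Regard each term as a matrix with row index $j$ and column index $i$. In each
case either all rows or all columns have norm at most $C$. So the whole matrix
has norm at most $C\sqrt n$, which gives the first formula. The second is its
mirror image.
\end{proof}

Let $\K$ be a bimodule over a tracial algebra $M$. The densities
$h_L(\eta),h_R(\eta)\in L_1(M)$ of $\eta\in\K$ are defined by
$\ip\eta{b\eta}=\tau(h_Lb)$ and $\ip\eta{\eta b}=\tau(h_Rb)$. They depend
continuously on $\eta$. We call $\eta$ \emph{subtracial} if $h_L,h_R\le1$. Then
$\ip\eta{b\eta b'}=\tau(\phi_\eta(b)b')$ for a completely positive map $\phi_\eta$
which is contractive on $L_1$, $L_2$ and $L_\infty$. For relative tensor products
we have $\phi_{\eta\ten\eta'}=\phi_{\eta'}\phi_\eta$. Bimodule projections and
tensor products preserve subtraciality.

We shall often work with a \emph{sequence of examples} in which $n\to\infty$. The
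index of the sequence is suppressed, and limits and the symbol $o(1)$ refer to a
fixed free ultrafilter. For a sequence of tracial algebras $P$ we denote by
$\Reg$ the closure, in the ultraproduct of the spaces $L_2(P)$, of the sequences
which are bounded in operator norm. Testing against the polar part shows that
\begin{equation}\label{sing}
 v\perp\Reg\quad\Longrightarrow\quad\|v\|_1=o(1).
\end{equation}

\section{Critical systems}

In this section we solve the Euler--Lagrange equation of \eqref{quot}. We write
$\{b,b'\}=bb'+b'b$.

\begin{theorem}\label{exist}
For large $n$ and $q\in I_a$ there are a selfadjoint $n$-tuple $y$ in
$\Gamma_q^n$ and a real number $\la=\la_n(q)$ such that
\begin{equation}\label{EL}
 \frac1n\sum_iy_iy_jy_i=\frac\la2\{\sigma,y_j\},\qquad
 \sigma=\frac1n\sum_iy_i^2 .
\end{equation}
Moreover:
\begin{enumerate}
\item[i)] The map $h\mapsto y(h)$ is $O(n)$-equivariant, and
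$\tau(y_jy_k)=\delta_{jk}$.
\item[ii)] $\|y(h)-x(h)\|_\infty\le Cn^{-1/2}\|h\|$ and
$|\la_n(q)-q|\le Cn^{-1/2}$.
\item[iii)] The function $\la_n$ is strictly increasing on $I_a$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1. A Banach algebra.} Let $q$ vary in the complex annulus
$\Omega=\{a/2<|q|<1-a/2\}$. Put $R=2/\sqrt a$. Let $\A$ be the space of series
$v=\sum_dv_d$, $v_d\in H^{\ten d}$, with
$\|v\|_\A=\sum_dR^d\|v_d\|_0<\infty$. For real $q$ the product of Wick words is
given by $W(v)W(w)=W(v*w)$, where for $v\in H^{\ten d}$ and $w\in H^{\ten e}$
\[ v*w=\sum_{k\le\min(d,e)}(1\ten B_k\ten1)(S_{d-k,k}v\ten S_{k,e-k}w), \]
see \cite{EP,No}. Here $S_{d,e}$ is the sum over shuffles, with weights
$q^{\operatorname{inv}}$, for which $P_{d+e}=(P_d\ten P_e)S_{d,e}$. The bilinear
form $B_k$ is $B_k(u\ten u')=\ip{u^*}{P_ku'}_0$, where $u^*$ is the reversed and
conjugated tensor.

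We use this formula for all $q\in\Omega$. Summing absolute values of the weights
gives $\|S_{d,e}\|\le C$ and $\|P_k\|\le(2/a)^k$. Therefore
\[ \|v*w\|_\A\le C\sum_k(2/a)^kR^{-2k}\,\|v\|_\A\|w\|_\A\le C\|v\|_\A\|w\|_\A .\]
The product is holomorphic in $q$. It is associative, because this is true for
real $q$. From now on we omit the $*$ and write $x_i=e_i$. For real $q$,
\eqref{haag} shows that $W:\A\to\Gamma_q^n$ has norm at most $C$.

Let $X$ be the space of tuples $\delta$ in $\A$ for which $h\mapsto\delta(h)$ is
$O(n)$-equivariant. In each degree $\|\delta(h)\|_0$ is constant on the real
unit sphere. So the norm $\|\delta\|_X=\|\delta_1\|_\A$ is the weighted sum of
the averaged norms of the homogeneous components.

The proof of Lemma \ref{basic} i)--iii) used only the relations \eqref{rel} and
the bounds on one row and one column. For complex $q$ these hold on the
undeformed Fock space, with $\ell_i^*$ and $r_i^*$ replaced by the degree
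lowering parts of left and right multiplication by $x_i$. All the operators
involved change the degree by at most two. Hence Lemma \ref{basic} i)--iii), with
$O=1$, remain true in $X$ for $q\in\Omega$.

\emph{Step 2. The equation with a fixed gauge.} Let $X_0\subset X$ consist of the
tuples without component of degree one. The tuples of degree one in $X$ are the
multiples of $x$. For $(\delta,\kappa)\in X_0\oplus\C$ we put $y=x+\delta$,
$\la=q+\kappa$ and
\[ b=\frac1n\sum_i\delta_ix_i,\qquad b'=\frac1n\sum_ix_i\delta_i . \]
With $\sigma$ as in \eqref{EL} we define $E:X_0\oplus\C\to X$ by
\[ E(\delta,\kappa)_j=\frac1n\sum_iy_iy_jy_i-\frac\la2\{\sigma,y_j\}
   -\frac q2[b-b',y_j]. \]
By Lemma \ref{basic}, $\|E(0,0)\|_X\le Cn^{-1/2}$. Up to an operator of norm
$Cn^{-1/2}$, the derivative of $E$ at the origin is
\[ (q^N-q)\delta_j-\kappa x_j+q(bx_j+x_jb')
   -\frac q2\{b+b',x_j\}-\frac q2[b-b',x_j]. \]
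The last three terms cancel. The remaining operator
$L(\delta,\kappa)=(q^N-q)\delta-\kappa x$ is invertible with $\|L^{-1}\|\le C$,
since $|q^d-q|\ge c$ for $d\ne1$. The nonlinear part of $E$ is an average of
products, so it has Lipschitz constant at most $C\rho$ on the ball of radius
$\rho\le1$. For large $n$ the map $\mathrm{id}-L^{-1}E$ is therefore a
$\frac12$-contraction of a ball of radius $c$. Its fixed point satisfies
\[ \|\delta\|_X+|\kappa|\le Cn^{-1/2}. \]
It is holomorphic in $q\in\Omega$, being a uniform limit of iterates. Cauchy's
estimate gives $|\la_n'(q)-1|\le Cn^{-1/2}$ on $I_a$. If $q$ is real, then
$E(\delta^*,\bar\kappa)=E(\delta,\kappa)^*$. By uniqueness $y$ is selfadjoint and
$\la$ is real. This proves iii).

\emph{Step 3. Removing the gauge term.} Let $q$ be real and $\chi=b-b'$. For every
tuple $y$ we have
\[ \sum_{i,j}[y_iy_jy_i,y_j]=0\quad\text{and}\quad
   \sum_j[\{\sigma,y_j\},y_j]=0 .\]
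Thus $E(\delta,\kappa)=0$ implies $\sum_j[[\chi,y_j],y_j]=0$. Taking the scalar
product with $\chi$ gives $\sum_j\|[\chi,y_j]\|_2^2=0$. So \eqref{EL} holds. By
equivariance $\tau(y_jy_k)=t\delta_{jk}$ with $t=1+O(n^{-1/2})$. Since \eqref{EL}
is homogeneous, we may replace $y$ by $t^{-1/2}y$. This gives i) and ii).
\end{proof}

For a $q$-gaussian $n$-system $x$ in any tracial algebra, the image of $y$ is
called the \emph{critical system} of $x$. The critical system of $Ox$ is $Oy$.
By ii), Lemma \ref{basic} also holds with $y$ in place of $x$. Multiplying
\eqref{EL} by $y_j$ and summing, we find $\la_n(q)=\mathcal Q(y)$.

\section{A local uniqueness result}

Let $P$ be a tracial von Neumann algebra. Two $n$-tuples $y,y'$ in $P$ are
\emph{conjugate} if $y=u(Oy')u^*$ for a unitary $u\in P$ and some $O\in O(n)$. In
that case $\mathcal Q(y)=\mathcal Q(y')$. We use the pseudometric
\[ d(y,y')=\inf_{u,O}\|y-u(Oy')u^*\| . \]
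For a $q$-gaussian $n$-system $x$ in $P$, let $\Lambda(x)$ be the norm of $\Phi_x$
on $L_2(P)\ominus L_2(W^*(x))$. It is zero if $x$ generates $P$.

\begin{theorem}\label{uniq}
For every $\gamma>0$ there is $\eps>0$ such that the following holds for large
$n$. Let $x$ and $x'$ be a $q$-gaussian and a $q'$-gaussian $n$-system in $P$,
with critical systems $y$ and $y'$. Assume that $q,q'\in I_a$ and
\[ |q-q'|\le\eps,\qquad d(y,y')\le\eps,\qquad
   \Lambda(x),\Lambda(x')\le|q|-\gamma . \]
Then $y$ and $y'$ are conjugate, and $q=q'$.
\end{theorem}

We first identify the approximate eigenvectors of $\Phi_{x',x}$. Let $\Pi$ be the
projection onto the span of $x_1,\dots,x_n$.

\begin{lemma}\label{eig}
Consider a sequence of examples with $\|x-x'\|=o(1)$ and
$\Lambda(x),\Lambda(x')\le|q|-\gamma$. If $z$ is an $n$-tuple in $L_2(P)$ with
$(\Phi_{x',x}-q)z=o(\|z\|)$, then $z-\Pi z=o(\|z\|)$.
\end{lemma}

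\begin{proof}
We begin with a single unit vector $z$. The selfadjoint operators $\Phi_{x',x}$
and $\Phi_x$ preserve $\Reg$ and agree on it. Let $v\perp\Reg$. By \eqref{sing},
\eqref{ultra} and Lemma \ref{basic} ii), the component of $|v|$ in $L_2(W^*(x))$
is asymptotically annihilated by $\Phi_x$. Hence
$\ip{|v|}{\Phi_x|v|}\le\Lambda(x)\|v\|^2+o(1)$, and the same holds for $|v^*|$ and
$x'$. Now \eqref{cs} gives
\[ |\ip v{\Phi_{x',x}v}|\le(|q|-\gamma)\|v\|^2+o(1). \]
Thus $z$ belongs to $\Reg$, and $(\Phi_x-q)z=o(1)$. By Lemma \ref{basic} ii) and
the assumption on $\Lambda(x)$, this implies $z-\Pi z=o(1)$.

For a tuple put $t=\|(\Phi_{x',x}-q)z\|/\|z\|$. The indices with
$\|(\Phi_{x',x}-q)z_j\|>\sqrt t\,\|z_j\|$ contribute at most $t\|z\|^2$ to
$\|z\|^2$. Among the other indices we apply the first part to the one which
maximizes $\|z_j-\Pi z_j\|/\|z_j\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniq}]
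Conjugacy implies $\la_n(q)=\la_n(q')$, and hence $q=q'$. So if the theorem
fails, there is a sequence of examples with $q-q'=o(1)$ and $d(y,y')=o(1)$ in
which $y$ and $y'$ are not conjugate.

\emph{Step 1. An optimal intertwiner.} On $L_2(P)\ominus\C1$ the operator $\Phi_y$
has norm at most $|q|+o(1)$. Expanding the square and using Lemma \ref{basic} i),
we obtain the spectral gap inequality
\begin{equation}\label{gap}
 \|v-\tau(v)\|_2\le C\|[v,y]\|\qquad(v\in L_2(P)).
\end{equation}
It implies $d(y,y')>0$. Otherwise, by compactness of $O(n)$, there would be $O$
and unitaries $u_k$ with $u_k(Oy')u_k^*\to y$. By \eqref{gap} the products
$u_ku_l^*$ would approach the scalars. After a change of phases a subsequence of
$(u_k)$ would converge, making $y$ and $y'$ conjugate.

We now allow unbounded intertwiners and put
\[ D=\min_{O}\ \inf_{\|\eta\|_2=1}\|(Oy')\eta-\eta y\| . \]
Replacing $x'$ by $Ox'$, we assume that the minimum is attained at $O=1$. For a
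unit vector $\eta=u|\eta|$, with $u$ unitary, put $z_j=y_j'\eta-\eta y_j$. The
absolute value does not increase the $L_2$-norm of commutators of selfadjoint
elements. Applied to
$\left(\begin{smallmatrix}0&\eta\\\eta^*&0\end{smallmatrix}\right)$ and
$y'_j\oplus y_j$, this gives $\|[|\eta|,y]\|\le\sqrt2\|z\|$, as in \cite{AY}.
Then \eqref{gap} yields
\begin{equation}\label{close}
 \||\eta|-1\|_2\le C\|z\|\quad\text{and}\quad\|u^*y'u-y\|\le C\|z\| .
\end{equation}
So $D\le d(y,y')\le CD$, and $0<D=o(1)$.

Let $T_j\eta=y_j'\eta-\eta y_j$ and $\Delta=\frac1n\sum_jT_j^2$. The bottom of the
spectrum of $\Delta$ is $D^2$. Choose $\eta$ in the spectral subspace for
$[D^2,D^2+D^4]$. Replacing $x'$ by $u^*x'u$, we may assume $\eta\ge0$. Then
\[ D^2\le\|z\|^2\le D^2+D^4,\qquad \Delta\eta=o(\|z\|),\qquad \|x-x'\|=o(1). \]

\emph{Step 2. Subtracting the two equations.} Put $\la=\la_n(q)$,
$\la'=\la_n(q')$, $\sigma'=\frac1n\sum_i(y_i')^2$ and
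\[ b=\frac1n\sum_iz_iy_i,\qquad b'=\frac1n\sum_iy_i'z_i . \]
Then $\sigma'\eta-\eta\sigma=b+b'$ and $\Delta\eta=b'-b$. Multiply \eqref{EL} for
$y'$ by $\eta$ on the right, multiply \eqref{EL} for $y$ by $\eta$ on the left,
and subtract. The Leibniz rule gives the exact identity
\begin{align*}
 \frac{\la'-\la}2\{\sigma',y_j'\}\eta
 &=\frac1n\sum_i(y_i'y_j'z_i+y_i'z_jy_i+z_iy_jy_i)\\
 &\quad-\frac\la2\big(\sigma'z_j+z_j\sigma+(b+b')y_j+y_j'(b+b')\big).
\end{align*}
By Lemma \ref{basic} i) and iii), the right hand side equals
\[ (\Phi_{x',x}-q)z_j+\frac q2\big(y_j'(b'-b)-(b'-b)y_j\big)+o(\|z\|). \]
Since $b'-b=o(\|z\|)$ and $y'\eta=x+o(1)$, we get
\[ (\Phi_{x',x}-q)z=(\la'-\la)(x+o(1))+o(\|z\|). \]
We also have $(\Phi_{x',x}-q)x=o(1)$. Taking the scalar product with $x$ shows
that $\la'-\la=o(\|z\|)$. Now Lemma \ref{eig} applies and gives
\begin{equation}\label{first}
 z-\Pi z=o(\|z\|).
\end{equation}

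\emph{Step 3. The linear part.} Define $\Theta,\Theta':\C^n\to L_2(P)$ by
$\Theta h=\eta y(h)$ and $\Theta'h=y'(h)\eta$. Their operator norms are at most
$C$. We identify a map on $\C^n$ with the tuple of its values on the basis, so
that $z=\Theta'-\Theta$. We claim that
\begin{equation}\label{gram}
 \Theta^*\Theta=1+o(\|z\|),\qquad \Theta'^*\Theta'=1+o(\|z\|).
\end{equation}
The entries of $\Theta^*\Theta-1$ are $\tau((\eta^2-1)(y_ky_j-\delta_{jk}))$, and
$\|\eta^2-1\|_1\le C\|z\|$ by \eqref{close}. For every scalar matrix $A$,
\[ \Big\|\sum_{j,k}A_{jk}(y_ky_j-\delta_{jk})\Big\|_\infty
   \le C\Big(\sum_{j,k}|A_{jk}|^2\Big)^{1/2}. \]
For $x$ in place of $y$ this is \eqref{haag}. The difference between the two
sums is controlled by Theorem \ref{exist} ii) and the Cauchy--Schwarz inequality
in $k$. By duality the averaged norm of $\Theta^*\Theta-1$ is at most
$Cn^{-1/2}\|z\|$. The argument for $\Theta'$ is the same.

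The map $\Theta$ is within $o(1)$ of $h\mapsto x(h)$ in operator norm. Hence
$\Theta\Theta^*$ is within $o(1)$ of $\Pi$. Put $B=\Theta^*\Theta'$. From
\eqref{first} and \eqref{gram} we obtain
\[ \Theta'=\Theta B+o(\|z\|),\qquad B^*B=1+o(\|z\|). \]
The matrix $B$ is real, since $B_{jk}=\tau(y_j\eta y_k'\eta)$. For $O\in O(n)$,
\[ \|(Oy')\eta-\eta y\|^2=\|y'\eta\|^2+\|\eta y\|^2-2\tr(BO). \]
The definition of $D$ therefore gives $2\tr|B|-2\tr B\le D^4$. Write $B=V|B|$
with $V$ orthogonal. Then $(1-V)|B|^{1/2}$ has averaged norm at most $D^2$. Hence
$B=|B|+o(\|z\|)=1+o(\|z\|)$. We conclude that $z=\Theta'-\Theta=o(\|z\|)$, which
is absurd.
\end{proof}

\section{Bimodules on Fock space}

In this section $M=\Gamma_p^m$ with $|p|\le1-a$. We denote the generators by
$s_1,\dots,s_m$, and put $H=\C^m$ and $\F=L_2(M)$. No constant depends on $m$.

For $-1\le r\le1$ let $\Hh(r)$ be the bimodule generated by a vector $\xi$ with
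\[ \ip\xi{b\xi b'}=\tau(r^N(b)b'). \]
Thus $\Hh(0)=\F\ten\F$ is the coarse bimodule. The formula
$J(b\xi b')=b'^*\xi b^*$ defines an antiunitary involution of $\Hh(r)$. We write
$\Hh_0=\F$ and $\Hh_k=\Hh(p^k)$.

To realize $\Hh_k$, add $k$ new orthonormal letters $f_1,\dots,f_k$ to $H$ and put
$\xi_k=f_1\ten\cdots\ten f_k$. We write $[v\,\xi_k\,w]$ for a concatenated tensor.
Then $\Hh_k$ is the closed span of the words $[v\,\xi_k\,w]$ with $v,w\in\F$, in
the larger Fock space. The algebras obtained by adding disjoint sets of letters
form commuting squares over $M$. So multiplication identifies
$\Hh_{k_1}\ten_M\cdots\ten_M\Hh_{k_t}$ with the closed span of the words
\[ [w_0\,\xi_{k_1}\,w_1\cdots w_{t-1}\,\xi_{k_t}\,w_t], \]
where the blocks use disjoint letters. The words with $w_1,\dots,w_{t-1}$ empty
span a copy of $\Hh_{k_1+\dots+k_t}$. We call it the \emph{top summand}.

\begin{lemma}\label{dec}
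\begin{enumerate}
\item[i)] $L_2(\Gamma_p^{2m})\ominus L_2(M)$ is a direct sum of copies of $\Hh_k$,
$k\ge1$.
\item[ii)] Let $M$ act on the left through the last $m$ generators and on the
right through the first $m$. Then $L_2(\Gamma_p^{2m})$ is a multiple of $\Hh(0)$.
\item[iii)] The complement of the top summand in
$\Hh_{k_1}\ten_M\cdots\ten_M\Hh_{k_t}$ is a direct sum of copies of $\Hh_k$ with
$k>k_1+\dots+k_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case the space is graded by the length of words. The generators of $M$
act by $\ell_i+\ell_i^*$ on the left and by $r_i+r_i^*$ on the right. These
operators satisfy \eqref{rel} with parameter $p$, except that
$[\ell_i^*,r_j]=\epsilon\delta_{ij}p^N$, where $\epsilon=0$ in ii) and
$\epsilon=1$ otherwise. Call a vector primitive if all $\ell_i^*$ and $r_i^*$
annihilate it. For a primitive unit vector $\eta$ of degree $k$, the relations
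give
\[ \ell_i^*\,r_{j_d}\cdots r_{j_1}\eta
  =\epsilon p^k\sum_{l}p^{l-1}\delta_{ij_l}\,
   r_{j_d}\cdots\widehat{r_{j_l}}\cdots r_{j_1}\eta . \]
Up to the factor $\epsilon p^k$, this is left annihilation in $\F$. Wick words
act on $\eta$ by creation only. It follows that
$\ip\eta{b\eta b'}=\tau((\epsilon p^k)^N(b)b')$, so $\eta$ generates
$\Hh(\epsilon p^k)$. This subspace is the span of all creation monomials applied
to $\eta$, and it is invariant under $\ell_i$, $r_i$ and their adjoints.

Orthogonal homogeneous primitive vectors generate orthogonal subspaces. These
exhaust the space, because a nonzero vector of lowest degree in their complement
would be primitive. It remains to note the possible degrees. In i) degree zero
has been removed. In iii) the space of lowest degree is spanned by
$[\xi_{k_1}\cdots\xi_{k_t}]$.
\end{proof}

For large $k$ the bimodule $\Hh_k$ is a small perturbation of the coarse one. If
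$\zeta\in\Hh_l$ and $h_R(\zeta)\le1$, we denote by $L_\zeta:\F\to\Hh_l$ the
contraction $v\mapsto\zeta v$.

\begin{lemma}\label{pert}
There is $k_0=k_0(a)$ such that the following holds for $k>k_0$ and $l\ge0$. The
map $U[v\,\xi_k\,w]=v\ten w$, for $v\in\Hh_l$ and $w\in\F$, is an isomorphism
\[ U:\Hh_l\ten_M\Hh_k\to\Hh_l\ten\F,\qquad \|U\|,\|U^{-1}\|\le1+C|p|^k. \]
If $\zeta\in\Hh_l$, $h_R(\zeta)\le1$ and $K\in\Hh_k$, then
\[ \|U(\zeta\ten K)-(L_\zeta\ten1)UK\|\le C|p|^{k-k_0}\|K\| . \]
\end{lemma}

\begin{proof}
Let $\F^+$ be the Fock space over $H$ and the $l$ letters of $\xi_l$, and let
$M^+$ be the corresponding algebra. Let $\Delta_i:\F^+\to\F^+\ten\F^+_i$ and
$\Delta^j:\F^+\to\F^+_j\ten\F^+$ be the adjoints of concatenation. They have norm
at most $C$ by \eqref{conc}.

In $\ip{[v\,\xi_k\,w]}{[v'\,\xi_k\,w']}$ we group the permutations according to the
number $i$ of letters going from $v$ to $w'$ and the number $j$ going from $w$ to
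$v'$. These letters cross the block $\xi_k$, and the two groups cross each other.
All other inversions lie within one of the four bundles of letters, or come from
splitting one of $v,w,v',w'$. With $\Sigma$ the flip, the scalar product equals
\[ \sum_{i,j\ge0}p^{k(i+j)+ij}
 \big\langle(1\ten\Sigma\ten1)(\Delta_iv\ten\Delta^jw),\,
 \Delta_jv'\ten\Delta^iw'\big\rangle . \]
The term $i=j=0$ is the scalar product of $\F^+\ten\F^+$. The other terms add up
to a form of norm at most $C|p|^k$. Choose $k_0$ so that this bound is at most
$\frac12$ for $k\ge k_0$. The first assertion follows.

For $z\in\C$ define a representation of the polynomials in the generators of
$M^+$ on $\F^+\ten\F$ by
\[ \pi_z(s_i)=s_i\ten1+z\,p^N\ten\ell_i^*,\qquad \pi_z(s(f))=s(f)\ten1, \]
where $f$ is a letter of $\xi_l$. Under $U$, left multiplication corresponds to
$\pi_{p^k}$. Let $b$ be a polynomial with $E_M(b^*b)\le1$, and let $F(z)$ be the
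restriction of $\pi_z(b)$ to $\F\ten\F$. Then $\|F(0)\|\le1$, and
$\|F(p^{k_0})\|\le2$ by the first part. Conjugation by $1\ten\omega^N$, with
$|\omega|=1$, turns $F(z)$ into $F(\omega z)$. So $\|F\|\le2$ on the circle of
radius $|p|^{k_0}$, and the Schwarz lemma gives
\[ \|F(p^k)-F(0)\|\le3|p|^{k-k_0}. \]
For $p=0$ this is trivial. This proves the second assertion when $\zeta$ is
given by a polynomial.

In general, approximate $\zeta$ in $L_2$ by polynomial vectors $\zeta'$ in
$\Hh_l$. Multiply $\zeta'$ on the right by polynomial approximations of
$\min(1,h_R(\zeta')^{-1/2})$. This gives polynomial approximants with $h_R\le1$,
and both terms in the inequality converge.
\end{proof}

\begin{cor}\label{decay}
Let $|q|\le1-a$ and let $x$ be a $q$-gaussian $n$-system in $M$. For $k>k_0$,
\[ \|\Phi_x\|_{\Hh_k}\le C\big(|p|^{k-k_0}+n^{-1/2}\big). \]
If $p^{2k}m<1$, then $\|\Phi_x\|_{\Hh_k}\le Cn^{-1/2}$.
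\end{cor}

\begin{proof}
Use Lemma \ref{pert} with $l=0$, and its mirror image. They show that
$U\Phi_xU^{-1}$ is within $C|p|^{k-k_0}$ of the corresponding operator on the
coarse bimodule, to which Lemma \ref{basic} iv) applies. If $p^{2k}m<1$, then
$p^{kN}$ is a Hilbert--Schmidt operator. The coefficient of $\xi_k$ then extends
to a normal state on $M\bar\ten M^{op}$, so $\Hh_k$ embeds in the coarse
bimodule.
\end{proof}

\section{Eigenvectors at the edge of the spectrum}

The tensor powers of an eigenvector are useful only if we can control their
norms. The next result provides this control, in an arbitrary bimodule.

\begin{prop}\label{tracial}
Consider a sequence of examples in which $q\in I_a$, $M=\Gamma_q^n$ has generators
$x$, and $\K$ is an $M$-bimodule. Put $\Phi=\Phi_x$. Let $\zeta\in\K$ be a unit
vector with
\[ \Phi\zeta=\mu\zeta+o(1),\qquad |\mu|=\|\Phi\|_\K,\qquad \lim|\mu|>0 . \]
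Then $\|h_L(\zeta)-1\|_1=o(1)$ and $\|h_R(\zeta)-1\|_1=o(1)$.
\end{prop}

\begin{proof}
By symmetry it suffices to treat $h_L$.

\emph{Step 1. Reduction to bounded densities.} In the ultraproduct of the spaces
$\K$, let $\Reg_L$ be the closure of the sequences $\eta$ with
$\sup\|h_L(\eta)\|_\infty<\infty$. It is invariant under $\Phi$. Let
$\eta\perp\Reg_L$, put $v=h_L(\eta)^{1/2}$, and let $e$ be the support of $v$. The
left module $\overline{M\eta}$ is isomorphic to $L_2(M)e$, with $\eta$
corresponding to $v$. The vector corresponding to $e$ lies in $\Reg_L$, so
$\tau(v)=o(1)$. The right action of $x_i$, compressed to this submodule, is right
multiplication by a selfadjoint $c_i\in eMe$ with $\|c_i\|_\infty\le C$. By
\eqref{cs}, \eqref{ultra} and Lemma \ref{basic} ii),
\[ |\ip\eta{\Phi\eta}|=\Big|\frac1n\sum_i\tau(vx_ivc_i)\Big|
   \le C\|v\|_2\ip v{\Phi v}^{1/2}=o(1). \]
Thus $\Phi$ vanishes on $\Reg_L^\perp$, and $\zeta\in\Reg_L$.

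\emph{Step 2. A dilation.} Let $\tilde M=\Gamma_q^{2n}$, with generators $x$ and
$x'$. Put
\[ \tilde\K=L_2(\tilde M)\ten_M\K=\K\oplus\K_0,\qquad
   \K_0=(L_2(\tilde M)\ominus L_2(M))\ten_M\K . \]
For $|r|\le1$ let $\iota_r:M\to\tilde M$ send $x$ to $x^r=rx+\sqrt{1-r^2}\,x'$.
Then $E_M\iota_r=r^N$. The left creation operators of $x'$ and their adjoints
commute with the right action of $M$. So they act on $\tilde\K$, where they
commute with the right action as well. As in Lemma \ref{basic} we get
$\|\Phi_{x',x}\|\le Cn^{-1/2}$, that is,
\begin{equation}\label{rot}
 \|\Phi_{x^r,x}-r\Phi\|_{\tilde\K}\le Cn^{-1/2}.
\end{equation}
If the left action on $\tilde\K$ is taken through $\iota_r$, then $\tilde\K$
contains $\Hh(r)\ten_M\K$. Lemma \ref{dec} i), with $(q,n)$ in place of $(p,m)$,
shows that $\K_0$ is a sum of such bimodules with $|r|\le|q|$. Therefore
$\|\Phi\|_{\K_0}\le|q|\max(|\mu|,\|\Phi\|_{\K_0})+o(1)$, and so
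\begin{equation}\label{knull}
 \|\Phi\|_{\K_0}\le|q\mu|+o(1).
\end{equation}

\emph{Step 3. Invariance of the density.} Let $b\in M$ be a contraction. Consider
the tuples
\[ Y_j=\zeta x_j,\qquad Z_j=bx_j\zeta-x_j\,q^N(b)\,\zeta \]
in $\K$, and the vector
\[ Z^\circ=\iota_q(b)\ten\zeta-1\ten q^N(b)\zeta\in\K_0 . \]
The eigenvector equation gives
\begin{equation}\label{YZ}
 \ip YZ=\mu\ip\zeta{(b-q^Nb)\zeta}+o(1),
\end{equation}
and Lemma \ref{basic} iii) gives $\Phi Y=q\mu Y+o(1)$.

We compare $Z$ with $Z^\circ$. For $g,g'\in M$ and $\eta,\eta'\in\K$ we have
\begin{align*}
 \frac1n\sum_j\ip{gx_j\eta}{g'x_j\eta'}&=\ip\eta{\Phi(g^*g')\eta'},\\
 \ip{\iota_q(g)\ten\eta}{\iota_q(g')\ten\eta'}&=\ip\eta{q^N(g^*g')\eta'} .
\end{align*}
If $g,g'$ and $h_L(\eta')$ are bounded, these differ by $O(n^{-1/2})$, by Lemma
\ref{basic} ii). Suppose for a moment that $h_L(\zeta)$ is bounded along the
sequence. For fixed $k$, the tuple $\Phi^kZ$ is an average of differences of
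tuples $(gx_j\eta)_j$ of this kind. The vector $\Phi_{x^q,x}^kZ^\circ$ is the same
average of the vectors $\iota_q(g)\ten\eta$. Hence, by \eqref{rot} and
\eqref{knull},
\[ \|\Phi^kZ\|=\|\Phi_{x^q,x}^kZ^\circ\|+o(1)\le2|q^2\mu|^k+o(1). \]
By continuity this bound holds for our vector $\zeta\in\Reg_L$. Since
$\ip Y{\Phi^kZ}=(q\mu)^k\ip YZ+o(1)$, we get $\lim|\ip YZ|\le2\lim|q|^k$ for every
$k$. So $\ip YZ=o(1)$.

The sequence of contractions $b$ was arbitrary. Thus \eqref{YZ} says that
$h=h_L(\zeta)$ satisfies $\|h-q^Nh\|_1=o(1)$. Iterating and using \eqref{ultra},
we find $\|h-1\|_1\le C|q|^k+o(1)$ for every $k$.
\end{proof}

\section{Locating the generators}

Throughout this section we consider a sequence of examples in which
$n\to\infty$, $q\in I_a$, $|p|\le1-a$, and $x$ is a $q$-gaussian $n$-system which
\emph{generates} $M=\Gamma_p^m$. We assume that
\begin{equation}\label{alt}
 |p|\le|q|\quad\text{or}\quad m\text{ is bounded}.
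\end{equation}
The symbols $N$ and $\Hh_k$ refer to the generators $s$ of $\Gamma_p^m$, and
$\Phi=\Phi_x$. From here on we use the results of sections 2 and 3 with $a/2$ in
place of $a$.

\begin{lemma}\label{lower}
We have $\sup_{k\ge1}\|\Phi\|_{\Hh_k}\ge|q|-o(1)$.
\end{lemma}

\begin{proof}
Suppose that the supremum is at most $|q|-\gamma$ for some $\gamma>0$. Let
$P=\Gamma_p^{2m}$, with generators $s$ and $s'$. Let $\alpha_t$ be the rotation of
$P$ with $\alpha_t(s_i)=\cos t\,s_i+\sin t\,s_i'$. By Lemma \ref{dec} i),
\[ \Lambda(\alpha_tx)=\Lambda(x)\le|q|-\gamma . \]
Let $y$ be the critical system of $x$. The function $t\mapsto d(y,\alpha_ty)$ is
continuous and vanishes at $0$. By Theorem \ref{uniq} it takes no value in
$(0,\eps]$ once $n$ is large. So it vanishes identically.

On the other hand, put $y'=\alpha_{\pi/2}y$. Lemma \ref{dec} ii) and Lemma
\ref{basic} iv) show that $\|\Phi_{Oy',y}\|\le Cn^{-1/2}$ on $L_2(P)$ for every
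$O$. Hence $d(y,y')^2\ge2-Cn^{-1/2}$, a contradiction.
\end{proof}

\begin{lemma}\label{unit}
The numbers $m$ are unbounded, and $|p|=|q|+o(1)$. There is a subtracial vector
$\zeta=J\zeta\in\Hh_1$ with $|\ip\zeta{\Phi\zeta}|=|p|+o(1)$ and the following
property. For every fixed $k\ge1$, the vector $\zeta^{\ten k}$ is within $o(1)$ of
a unit vector in the top summand of $\Hh_1^{\ten k}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lower} we can choose $j\ge1$ and a number $\mu$ in the spectrum of
$\Phi$ on $\Hh_j$, with $|\mu|=\|\Phi\|_{\Hh_j}\ge|q|-o(1)$. Since $J$ commutes
with $\Phi$, there is a unit vector $\zeta=J\zeta$ with
$\Phi\zeta=\mu\zeta+o(1)$. Its two densities coincide; call them $h$. Proposition
\ref{tracial} gives $\|h-1\|_1=o(1)$. We replace $\zeta$ by $g\zeta g$, where
$g=\min(1,h^{-1/2})$. This moves $\zeta$ by $o(1)$ and makes it subtracial.

Now $\phi=\phi_\zeta$ is a selfadjoint contraction on $L_2(M)$, and
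$\|1-\phi(1)\|_1=o(1)$. Consequently, for subtracial $\eta$ and fixed $k,k'$,
\begin{equation}\label{pad}
 \|\zeta^{\ten k}\ten\eta\ten\zeta^{\ten k'}\|=\|\eta\|+o(1).
\end{equation}
In particular $\|\zeta^{\ten k}\|=1+o(1)$.

For $l=1,2$, let $\nu_l$ be the limit of the averages of the spectral measures of
$\phi$ at the $n^l$ vectors $x_{i_1}\cdots x_{i_l}$. It is a probability measure
on $[-1,1]$, and
\[ \int t^k\,d\nu_l(t)=\lim\ip{\zeta^{\ten k}}{\Phi^l\zeta^{\ten k}}. \]
Its mean is $\lim\mu^l$. By Lemma \ref{dec} iii), $\zeta^{\ten k}$ lies in a sum of
bimodules $\Hh_i$ with $i\ge jk$. If $m$ were bounded, the second part of
Corollary \ref{decay} would make all high moments of $\nu_l$ vanish. This is
impossible, because $\lim\mu\ne0$. So $|p|\le|q|$ by \eqref{alt}.

The first part of Corollary \ref{decay} now gives
\[ \Big|\int t^k\,d\nu_l(t)\Big|\le\lim\big(C|p|^{jk-k_0}\big)^l\qquad(k>k_0). \]
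Hence $\nu_l$ is supported in $\{|t|\le\lim|p|^{jl}\}$. Its mean has modulus at
least $\lim|q|^l$. It follows that $j=1$, that $\lim|p|=\lim|q|=\lim|\mu|$, and
that $\nu_l$ is the point mass at $\lim\mu^l$. Using this for $l=1$ and $l=2$, we
obtain
\[ \Phi\,\zeta^{\ten k}=\mu^k\zeta^{\ten k}+o(1)\qquad(k\ge1). \]
By Corollary \ref{decay} there is a constant $i_0$, independent of $k$, such that
$\|\Phi\|_{\Hh_i}\le\frac12|\mu|^k+o(1)$ uniformly for $i>k+i_0$. So the component
of $\zeta^{\ten k}$ in any sum of such bimodules is $o(1)$.

Let $Q$ be the projection of $\Hh_1^{\ten k}$ onto the complement of the top
summand. On $(\Hh_1^{\ten k})^{\ten t}$ consider the commuting bimodule
projections $Q_1,\dots,Q_t$, where $Q_u$ acts as $Q$ on the $u$-th factor. By
Lemma \ref{dec} iii), the subspace on which $\sum_uQ_u>i_0$ is a sum of bimodules
$\Hh_i$ with $i>kt+i_0$. Together with \eqref{pad} this gives
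\[ t\lim\|Q\zeta^{\ten k}\|^2
   =\lim\Big\langle\zeta^{\ten kt},\sum_uQ_u\,\zeta^{\ten kt}\Big\rangle\le i_0 . \]
Since $t$ is arbitrary, $Q\zeta^{\ten k}=o(1)$.
\end{proof}

Let $\Pi_s$ be the projection onto the span of $s_1,\dots,s_m$.

\begin{lemma}\label{locate}
There are unitaries $u\in M$ with $u^*xu-\Pi_s(u^*xu)=o(1)$.
\end{lemma}

\begin{proof}
Let $\zeta$ be as in Lemma \ref{unit}, and let $\zeta_l\in\Hh_l$ be the top
component of $\zeta^{\ten l}$. It is subtracial, and $\zeta_1=\zeta$. Fix $k>k_0$.
We write $\approx$ for equality up to an error whose limit along the sequence
tends to zero as $k\to\infty$.

Let $l=1$ or $l=k$. The vector $\zeta_l\ten\zeta_k$ is within $o(1)$ of a unit
vector in the top summand of $\Hh_l\ten_M\Hh_k$. The map $U$ of Lemma \ref{pert}
carries this summand onto $\overline{M\xi_l}\ten\F$. Let $E_l$ be the projection
of $\Hh_l$ onto $\overline{M\xi_l}$. Lemma \ref{pert} gives
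\[ \|(E_lL_{\zeta_l}\ten1)U\zeta_k\|\approx1,\qquad\|U\zeta_k\|\approx1 . \]
Take a Schmidt decomposition $U\zeta_k=\sum_it_i\,v_i\ten w_i$. Then
$\sum_it_i^2\approx1$ and $\sum_it_i^2\|E_l(\zeta_lv_i)\|^2\approx1$, while
$\|E_l(\zeta_lv_i)\|\le1$ for all $i$. So one of the unit vectors $v=v_i$
satisfies $\|E_l(\zeta_lv)\|\approx1$ for both values of $l$. This means that
\[ \zeta v\approx v'\xi_1,\qquad \zeta_kv\approx v''\xi_k \]
for some unit vectors $v',v''\in L_2(M)$.

We compare right densities in the second relation. The density of $\zeta_kv$ is
at most $v^*v$ and has trace $\approx1$. The density of $v''\xi_k$ is
$p^{kN}(v''^*v'')$, which is $\approx1$ in $L_1$ by \eqref{ultra}. Hence
$v^*v\approx1$ in $L_1$, and so $v\approx u$ in $L_2$ for a unitary $u$.

The first relation becomes $\zeta\approx v'\xi_1u^*$. Put $w=u^*v'$. From
$J\zeta=\zeta$ we get $w\xi_1\approx\xi_1w^*$. Therefore
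\[ 1\approx|\ip{w\xi_1}{\xi_1w^*}|=|\ip w{p^Nw^*}|
   \le|\tau(w)|^2+|p|\,\|w-\tau(w)\|_2^2 . \]
Thus $w$ is approximately a scalar, and $\zeta$ is approximately a unimodular
multiple of $u\xi_1u^*$. The tuple $b=u^*xu$ has mean zero and norm one, and
\[ |p|\approx|\ip\zeta{\Phi\zeta}|\approx|\ip b{p^Nb}|
   \le|p|\,\|\Pi_sb\|^2+p^2\|b-\Pi_sb\|^2 . \]
Since $|p|-p^2\ge c$, we get $b\approx\Pi_sb$. Finally we let $k$ tend to
infinity slowly along the sequence.
\end{proof}

\begin{theorem}\label{global}
For almost all terms of the sequence we have $m=n$ and $p=q$, and the critical
systems of $x$ and $s$ are conjugate.
\end{theorem}

\begin{proof}
We replace $x$ by $u^*xu$, with $u$ from Lemma \ref{locate}. The map
$h\mapsto\Pi_sx(h)$ is given by a real contraction from $\R^n$ to $\R^m$, whose
averaged norm tends to one. Take its singular value decomposition and rotate $x$
and $s$ accordingly. With $n'=\min(n,m)$ we obtain
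\begin{equation}\label{near}
 \frac{n'}n=1-o(1),\qquad\frac1n\sum_{j\le n'}\|x_j-s_j\|_2^2=o(1).
\end{equation}
Let $N_x$ be the number operator of $x$ on $L_2(M)$. Apply Lemma \ref{basic} ii)
to $x$ and to $(s_1,\dots,s_{n'})$. Together with \eqref{near} it shows that
$q^{N_x}$ and $p^N$ agree on $\Reg$. Both operators vanish on $\Reg^\perp$, by
\eqref{sing} and \eqref{ultra}. Hence
\[ \|q^{N_x}-p^N\|=o(1). \]
Comparing the spectra gives $p=q+o(1)$. The spectral projections for the isolated
eigenvalues $q$ and $p$ are then at distance $o(1)$. Their ranks are $n$ and $m$,
so $m=n$.

By \eqref{near} and Theorem \ref{exist} ii), the two critical systems are now at
distance $o(1)$. Both $x$ and $s$ generate $M$, so $\Lambda(x)=\Lambda(s)=0$.
Theorem \ref{uniq} completes the proof.
\end{proof}

\section{Applications to the isomorphism problem}

We can now deduce the results stated in the introduction.

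\begin{proof}[Proof of Theorem \ref{main}]
If the theorem fails, there is a sequence of isomorphisms
$\Gamma_q^n\cong\Gamma_p^m$ with $n\to\infty$ and $(p,m)\ne(q,n)$. They preserve
the traces, because the algebras are factors. After passing to a subsequence,
either \eqref{alt} holds, or $|p|>|q|$ and $m\to\infty$. In the second case
$p\in I_a$, and \eqref{alt} holds with the roles of the two algebras exchanged.
Both cases contradict Theorem \ref{global}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
Parts i) and ii) are contained in Theorem \ref{exist}. If $\theta$ is an
automorphism, then $\theta(x)$ is a generating $q$-gaussian $n$-system with
critical system $\theta(y)$. By Theorem \ref{global}, applied to a sequence of
would-be counterexamples, $\theta(y)$ is conjugate to $y$ for all large $n$.

For uniqueness, let $G$ be the group of those $O\in O(n)$ for which there is a
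unitary $u$ with $y(Oh)=u\,y(h)\,u^*$ for all $h$. For such a pair we have
$\Phi_{Oy,y}u=u\sigma$. Lemma \ref{basic} i) and ii) give
\[ \|u-\tr(O)q^Nu\|_2\le Cn^{-1/2}, \]
and so $\|u-\tau(u)\|_2\le Cn^{-1/2}$. It follows that
\[ \|Oh-h\|=\|[u,y(h)]\|_2\le Cn^{-1/2}\|h\| . \]
For large $n$ every element of $G$ satisfies $\|O-1\|<1$, which forces $G=\{1\}$.
Then $u$ commutes with $y$, and it is a scalar by \eqref{gap}. Thus
$\theta\mapsto O$ is a well-defined homomorphism which vanishes on inner
automorphisms. By equivariance of $y$, the natural action of $O(n)$ is a section.
\end{proof}

The span of the generators in $L_1$ does not depend on $q$, up to complete
isomorphism \cite{Ju}. The isometric structure of the whole space does.

\begin{cor}
Let $(q,n)$ and $(p,m)$ be as in Theorem \ref{main}, and let $1\le r<\infty$,
$r\ne2$. If $L_r(\Gamma_q^n)$ and $L_r(\Gamma_p^m)$ are linearly isometric, then
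$p=q$ and $m=n$.
\end{cor}

\begin{proof}
The two algebras are Jordan $^*$-isomorphic, by \cite{Ka} for $r=1$ and by
\cite{Sh} for $r>1$. Since $\Gamma_q^n$ is a factor, they are isomorphic or
anti-isomorphic. Reversing words gives an anti-automorphism of $\Gamma_q^n$, so
Theorem \ref{main} applies.
\end{proof}

\begin{rem}{\rm
Our argument gives no explicit value for $n_0(a)$. It also leaves open whether
the restriction $|p|\le1-a$ in Theorem \ref{main} can be removed. For fixed $n$
there remains a range of parameters covered neither by \cite{GS} nor by the
present paper.}
\end{rem}

\begin{prob}
Determine the smallest $n$, as a function of $q$, for which $\Gamma_q^n$ remembers
$q$. Is there an analogue of Theorem \ref{main} for finitely generated
$q$-Araki--Woods factors?
\end{prob}

\noindent AMS Subject classification 2020: 46L36, 46L54, 46L53.

\end{document}
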